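\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{quest}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\bq}{\mathbb Q}
\newcommand{\bz}{\mathbb Z}
\newcommand{\bc}{\mathbb C}
\newcommand{\bp}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spe}{sp}

\begin{document}
\title[Relations among zero-cycles]{Relations among zero-cycles on complex varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Matsumoto's theorem presents $K_2$ of a field by one algebraic family of relations. We show that Chow groups of zero-cycles have no such presentation in general. On every complex projective K3 surface, every complex abelian surface and the very general surface of degree at least $4$ in $\bp^3$, rational equivalence is generated neither by an algebraic family of relations nor by curves of bounded degree. In particular, no algebraic analogue of the Steinberg relation presents the Albanese kernel of a product of two elliptic curves. We also bound from below the length of a generating set of relations, and we show that Somekawa's $K$-groups, unlike Milnor's, are not defined by quadratic relations.
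\end{abstract}

\maketitle

\section{Introduction}

In \cite{Mumford} Mumford proved that the Chow group of zero-cycles of a complex surface with $p_g>0$ is too large to be parametrized by a variety. This group still has an algebraic family of generators, namely the points of the surface, and one may ask whether it has an algebraic family of relations. Let $\Rat(X)\subset Z_0(X)$ be the group of zero-cycles rationally equivalent to zero.

\begin{quest}\label{question}
Let $X$ be a smooth projective complex variety. Are there a $\bc$-scheme $T$ of finite type, morphisms $x_1,\dots,x_m:T\to X$ and integers $n_1,\dots,n_m$ such that the cycles
\begin{equation}\label{family}
z(u)=\sum_i n_i[x_i(u)],\qquad u\in T(\bc),
\end{equation}
generate $\Rat(X)$?
\end{quest}

We call (\ref{family}) an \emph{algebraic family} of zero-cycles. For curves the answer is positive by Abel's theorem. The size of the group is no obstruction in itself. Indeed $K_2(\bc)$ is just as large, and by Matsumoto's theorem \cite{Milnor} it is the quotient of $\bc^\times\otimes\bc^\times$ by the Steinberg relations $u\otimes(1-u)$.

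The analogy is closest for a product of elliptic curves $E\times E'$. Its Albanese kernel is the image of the map
\begin{equation}\label{symbol}
E(\bc)\otimes E'(\bc)\longrightarrow CH_0(E\times E'),\qquad
a\otimes b\mapsto\langle a,b\rangle:=[a,b]-[a,0]-[0,b]+[0,0].
\end{equation}
The Steinberg relation holds in this group when $E$ and $E'$ degenerate to nodal cubics, and the problem is to find what replaces it in the smooth case. Esnault and Levine \cite{EL} ruled out the obvious candidate, obtained from the Tate parametrizations. The kernel of (\ref{symbol}) is generated by Weil reciprocity laws \cite{Somekawa,RS}, but this description involves all curves mapping to $E\times E'$. Gazaki and Love \cite{GL} obtain many relations from hyperelliptic curves. We know of no printed statement of Question \ref{question} in this generality, and of no variety for which it had been answered negatively.

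Our first aim is to give such an answer. Fix a polarization, and let $\Rat_\delta(X)\subset\Rat(X)$ be the subgroup generated by the divisors of rational functions on integral curves of degree at most $\delta$.

\begin{thm}\label{main}
Let $X$ be a smooth projective complex variety with a surjective morphism onto one of the following.
\begin{enumerate}
\item A K3 surface.
\item An abelian surface.
\item A very general surface of degree $d\geq4$ in $\bp^3$.
\item A smooth projective variety whose group of one-cycles modulo algebraic equivalence has infinite rank.
\end{enumerate}
Then $\Rat(X)/\Rat_\delta(X)$ has infinite rank for every $\delta$, and no algebraic family of zero-cycles generates $\Rat(X)\otimes\bq$.
\end{thm}

There is no genericity assumption in (1) and (2). Case (4) includes the very general quintic threefold \cite{Clemens}.

\begin{cor}\label{maincor} The following statements hold.
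\begin{itemize}
\item For a surface of Kodaira dimension at most $0$, Question \ref{question} has a positive answer if and only if $p_g=0$.
\item Let $E,E'$ be any complex elliptic curves. There are no morphisms $a_i:T\to E$ and $b_i:T\to E'$, $1\leq i\leq m$, with $T$ of finite type, such that the elements $\sum_i a_i(u)\otimes b_i(u)$ generate the kernel of \emph{(\ref{symbol})}, even after tensoring with $\bq$.
\item On a very general surface of degree $d\geq5$ in $\bp^3$, the divisors of functions on curves of bounded geometric genus do not generate $\Rat(X)\otimes\bq$.
\end{itemize}
\end{cor}

These results are proven in Section \ref{sect-surfaces}. The argument runs as follows. Spread $X$ out over a ring of finite type over $\bz$, and let $Y/k$ be a geometric fibre, possibly of positive characteristic. A point of $X$ depending on a transcendental parameter $t$ reduces to a point of $Y$ over $\overline{k(t)}$, which sweeps out a curve in $Y$. This gives a height on zero-cycles with values in $CH_1(Y)\otimes\bq$. The height does not respect rational equivalence. Every curve of $Y$ is the height of some relation, while relations on curves of degree at most $\delta$ only produce curves of degree at most $\delta$. A bound for the relations on $X$ is therefore a bound for generators of $CH_1(Y)\otimes\bq$, uniform in $Y$. For surfaces, no such bound exists when the Picard number jumps on a dense set of fibres.

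The jumps needed for (1) and (2) come from a deep theorem, due to Charles \cite{Charles} for products of elliptic curves and to Shankar, Shankar, Tang and Tayou \cite{SSTT,Tayou} for K3 surfaces. Their use to produce curves of unbounded degree is borrowed from Li and Liedtke \cite{LL}. The link between Picard jumps and vertical components of divisors appears in the work of Mildenhall \cite{Mildenhall} and Asakura--Saito \cite{AS} on torsion zero-cycles. The passage from zero-cycles over the function field of a curve to one-cycles is studied by Kahn \cite{Kahn}.

Our second aim is to apply the same height to two other measures of complexity. A \emph{relation of length $N$} is an element of $\Rat(X)$ of the form $\sum_{i=1}^N([x_i]-[y_i])$, with no condition on the curves involved. On a surface of degree $d$ in $\bp^3$, lines give relations of length $d$. We show that relations of length about $d^3/24$ or more are needed.

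\begin{thm}\label{length}
Let $X\subset\bp^3$ be a very general surface of degree $d\geq4$, and set $p_g=\binom{d-1}{3}$. If $4N<p_g-1$, then the relations of length $N$ do not generate $\Rat(X)\otimes\bq$.
\end{thm}

Somekawa's groups $K(F;G_1,\dots,G_n)$ of semi-abelian varieties reduce to $K_n^M(F)$ when every $G_i$ is $\mathbb G_m$ \cite{Somekawa}. In that case all relations follow from relations in two variables.

\begin{thm}\label{somekawa}
For every $n\geq3$ there is a complex Jacobian $J$ such that the relations defining $K(\bc;J,\dots,J)$, with $n$ factors, do not follow from relations in fewer variables, even after tensoring with $\bq$. For $n=3$ one may take the Jacobian of a very general curve of genus at least $3$.
\end{thm}

We do not answer Question \ref{question} for every surface with $p_g>0$, since our method gives nothing for a surface without Picard jumps. Nor do we decide whether relations of some finite length always suffice.

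\vspace{0.3cm}
\noindent{\bf Notations.} Projective schemes are given with a (relatively) very ample line bundle $H$, which is used to compute degrees. The groups $\Rat_\delta(X)\subset\Rat(X)\subset Z_0(X)$ are defined as above over any field, and $\Rat(X)=\bigcup_\delta\Rat_\delta(X)$. We write $M_\bq=M\otimes\bq$, and $\rho$ for the geometric Picard number. A surface in $\bp^3_\bc$ is \emph{very general} if it lies over the generic point of the $\bq$-scheme of surfaces of its degree. We use freely that the kernel of $CH_0(X)\to CH_0(X_L)$ is torsion for any field extension $L$ (\cite{Bloch}, Appendix to Lecture 1).

\tableofcontents

\section{Bounded relations}

\subsection{Specialization}
Let $R$ be a discrete valuation ring with uniformizer $\pi$, fraction field $F$ and residue field $\kappa$, and let $\X$ be a projective $R$-scheme. The closure $\overline x$ of a closed point $x\in\X_F$ is finite and flat over $R$. We define
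$$\spe:Z_0(\X_F)\longrightarrow Z_0(\X_\kappa),\qquad [x]\mapsto[\overline x_\kappa].$$

\begin{lem}\label{sp} The map $\spe$ has the following properties.
\begin{enumerate}
\item It preserves degrees and effective cycles, and it commutes with base change along extensions of discrete valuation rings.
\item It maps $\Rat_\delta(\X_F)$ to $\Rat_\delta(\X_\kappa)$.
\item Let $\cS\subset\X$ be an integral closed subscheme, flat of relative dimension one, with $[\cS_\kappa]=\sum m_i[\Gamma_i]$. Let $g$ be a rational function on $\cS$ which is a unit at the generic point of each $\Gamma_i$. Then we have an equality of cycles
$$\spe(\dv(g|_{\cS_F}))=\sum_i m_i\dv(g|_{\Gamma_i}).$$
\end{enumerate}
\end{lem}

\begin{proof}
If $W\subset\X$ is finite and flat over $R$, then $\spe[W_F]=[W_\kappa]$ by \cite[Lemma A.2.7]{Fulton}. Such subschemes are stable under base change, and (1) follows.

Let $\Gamma\subset\X_F$ be an integral curve of degree at most $\delta$, with closure $\cS$. Specialization on $\cS$ respects rational equivalence \cite[\S20.3]{Fulton}, so that $\spe(\Rat(\Gamma))\subset\Rat(\cS_\kappa)$. By flatness the curve $\cS_\kappa$ has degree at most $\delta$, hence so do its components. This gives (2).

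For (3) we compare coefficients at a closed point $s\in\cS_\kappa$. Set $A=\cO_{\cS,s}$. The function $g$ is a quotient of two elements of $A$ lying in no minimal prime of $\pi A$, so we may suppose that $g$ is such an element. The two coefficients are then
$$\sum_{\mathfrak q\ni g}\mathrm{length}(A_{\mathfrak q}/g)\,\mathrm{length}(A/(\mathfrak q,\pi))
\quad\text{and}\quad
\sum_{\mathfrak p\ni\pi}\mathrm{length}(A_{\mathfrak p}/\pi)\,\mathrm{length}(A/(\mathfrak p,g)),$$
where $\mathfrak p$ and $\mathfrak q$ have height one. Their equality is the local identity in Case 1 of the proof of \cite[Theorem 2.4]{Fulton}.
\end{proof}

\begin{lem}\label{retraction}
Let $X$ be projective over an algebraically closed field $K$. Let $T$ be a smooth $K$-variety with generic point $\eta$, and let $u\in T(K)$. There is a homomorphism
$$r_u:Z_0(X_{K(T)})\longrightarrow Z_0(X)$$
which preserves degrees, effective cycles and each $\Rat_\delta$, and which sends $[x(\eta)]$ to $[x(u)]$ for every morphism $x:T\to X$. In particular $r_u$ is left inverse to base change.
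\end{lem}

\begin{proof}
A regular system of parameters at $u$ defines a flag of subvarieties from $T$ down to $u$, each smooth at $u$ and of codimension one in the previous one. Compose the corresponding specialization maps and apply Lemma \ref{sp}.
\end{proof}

\subsection{Algebraic families}
In this subsection $X$ is a smooth projective complex variety.

\begin{defn}
We say that $X$ \emph{has bounded relations} if $\Rat(X)_\bq=\Rat_\delta(X)_\bq$ for some $\delta$.
\end{defn}

This property does not depend on $H$. It holds as soon as $\Rat(X)/\Rat_\delta(X)$ has finite rank for one $\delta$, because finitely many relations lie in a single $\Rat_{\delta'}(X)$.

\begin{prop}\label{families}
Let $z(u)$, $u\in T(\bc)$, be an algebraic family of zero-cycles lying in $\Rat(X)_\bq$. Then there is a $\delta$ such that $z(u)\in\Rat_\delta(X)_\bq$ for all $u$. Hence, if an algebraic family generates $\Rat(X)_\bq$, then $X$ has bounded relations.
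\end{prop}

\begin{proof}
After stratifying $T$ we may suppose that it is smooth and integral. We argue at the generic point as in \cite{BS}. The data descend to $X_0$ and $T_0$ over a countable algebraically closed field $k\subset\bc$. A $k$-embedding $k(T_0)\subset\bc$ is a point of $T(\bc)$, so the generic member of the family is torsion in $CH_0(X_{0,k(T_0)})$. Therefore $mz(\eta)\in\Rat_\delta(X_{\bc(T)})$ for some $m>0$ and some $\delta$. Applying $r_u$ gives $mz(u)\in\Rat_\delta(X)$ for every $u$.
\end{proof}

\begin{prop}\label{positive}
If the Albanese map is injective on the degree zero part of $CH_0(X)$, then Question \ref{question} has a positive answer for $X$.
\end{prop}

\begin{proof}
Fix $o\in X$, and choose $g$ such that the sum map $X^g\to\mathrm{Alb}(X)$ is surjective. The relations of length $g+1$ are defined by an equation in $\mathrm{Alb}(X)$, so they form an algebraic family. Modulo this family, an effective cycle of degree $g+1$ is the sum of $[o]$ and an effective cycle of degree $g$. By induction, any cycle of degree zero is congruent to a difference of two effective cycles of degree $g$. If the cycle lies in $\Rat(X)$, this difference is a member of the family.
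\end{proof}

\begin{lem}\label{quotient}
Let $\varphi:X\to X'$ be a surjective morphism of smooth projective complex varieties. If $X$ has bounded relations, then so does $X'$.
\end{lem}

\begin{proof}
Every curve in $X'$ is the image of a curve in $X$. Pulling back functions, we get $\varphi_*\Rat(X)_\bq=\Rat(X')_\bq$. Choose $c$ such that $cH-\varphi^*H'$ is ample. Taking norms of functions, we get $\varphi_*\Rat_\delta(X)\subset\Rat_{c\delta}(X')$.
\end{proof}

\section{A height with values in one-cycles}

\subsection{Constant varieties}\label{sect-h}
Let $Y$ be a projective variety over an algebraically closed field $k$, and let $\Lambda$ be an algebraic closure of $k(t)$. A point $y\in Y(\Lambda)$ is defined over a finite extension $k(B)$ of $k(t)$, where $B$ is a smooth projective curve. We view it as a morphism $y:B\to Y$ and set
$$h(y):=\frac{y_*[B]}{[k(B):k(t)]}\in CH_1(Y)_\bq.$$
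This is independent of $B$. It extends to a homomorphism $h:Z_0(Y_\Lambda)\to CH_1(Y)_\bq$, which commutes with push-forward along $k$-morphisms. We also apply $h$ to cycles defined over subfields of $\Lambda$.

\begin{lem}\label{height} The following statements hold.
\begin{enumerate}
\item Let $\Gamma\subset Y_{k(B)}$ be an integral curve with closure $S\subset Y\times B$, and let $g$ be a non-zero rational function on $\Gamma$. Then $h(\dv g)$ is a linear combination of components of fibres $S_b\subset Y$, $b\in B(k)$. These components have degree at most $\deg\Gamma$.
\item Let $\Gamma\subset Y$ be an integral curve and let $f\in k(\Gamma)$ be non-constant. Then the divisor of $f-t$ on $\Gamma_{k(t)}$ satisfies $h(\dv(f-t))=[\Gamma]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p:Y\times B\to Y$ be the projection. For a zero-cycle $z$ on $Y_{k(B)}$ with closure $\overline z$ we have
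$$h(z)=p_*\overline z/[k(B):k(t)].$$
Indeed, a closed point $y$ with residue field $k(B')$ splits over $\Lambda$ into $[k(B'):k(B)]$ points, counted with multiplicity, and each has height $p_*[\overline y]/[k(B'):k(t)]$.

The divisor of $g$ on the surface $S$ is the closure of its divisor on $\Gamma$ plus a combination $v$ of components of fibres. Its push-forward vanishes in $CH_1(Y)$, so that
$$h(\dv g)=-p_*v/[k(B):k(t)].$$
Since $S$ is flat over $B$, each fibre has degree $\deg\Gamma$. This proves (1). In case (2) we have $S=\Gamma\times\bp^1$ and $v=-[\Gamma\times\{\infty\}]$.
\end{proof}

\subsection{Smooth specializations}\label{sect-theta}

\begin{lem}\label{dvr}
Any countable noetherian local subring of $\bc$ which is not a field is dominated by a countable discrete valuation ring $R\subset\bc$ with algebraically closed residue field.
\end{lem}

\begin{proof}
The ring is dominated by a discrete valuation ring of its fraction field \cite[7.1.7]{EGA}. Adjoining a root of a monic polynomial with irreducible reduction gives a discrete valuation ring with the same uniformizer. We take for $R$ the union of a suitable countable chain of such extensions.
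\end{proof}

Let $R\subset\bc$ be a countable discrete valuation ring with uniformizer $\pi$ and algebraically closed residue field $k$. Let $\X$ be a smooth projective $R$-scheme with geometrically connected fibres, and set $X=\X_\bc$ and $Y=\X_k$. Choose $t\in\bc$ transcendental over $R$. Then $R[t]_{(\pi)}$ is a discrete valuation ring with residue field $k(t)$. Let $F$ be its fraction field and $K$ the algebraic closure of $F$ in $\bc$.

We fix a valuation ring $V$ of $K$ dominating $R[t]_{(\pi)}$. Its residue field is an algebraic closure $\Lambda$ of $k(t)$. A point $x\in\X(K)=\X(V)$ has a reduction $\bar x\in Y(\Lambda)$, and we define
$$\theta:Z_0(\X_K)\longrightarrow CH_1(Y)_\bq,\qquad[x]\mapsto h(\bar x).$$
If $F'\subset K$ is finite over $F$, then $V\cap F'$ is a discrete valuation ring whose residue field is finite over $k(t)$. By Lemma \ref{sp}(1) we have $\theta=h\circ\spe$ on $Z_0(\X_{F'})$.

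\begin{thm}\label{theta} The map $\theta$ has the following properties.
\begin{enumerate}
\item The group $\theta(\Rat_\delta(\X_K))$ lies in the span of the curves of $Y$ of degree at most $\delta$.
\item The group $\theta(\Rat(\X_K))$ contains the class of every integral curve of $Y$.
\end{enumerate}
\end{thm}

\begin{proof}
An element of $\Rat_\delta(\X_K)$ comes from $\Rat_\delta(\X_{F'})$ for some finite extension $F'/F$. So (1) follows from Lemma \ref{sp}(2) and Lemma \ref{height}(1).

Let $\Gamma\subset Y$ be an integral curve with generic point $\gamma$. As $Y$ is regular, $\pi$ belongs to a regular system of parameters $\pi,u_1,\dots,u_r$ of $\cO_{\X,\gamma}$. The prime ideal $(u_1,\dots,u_r)$ defines an integral closed subscheme $\cS\subset\X$. It is flat over $R$, and $\Gamma$ is a component of $\cS_k$ of multiplicity one. In particular $\cS$ has relative dimension one. Let $\Gamma_1,\dots,\Gamma_s$ be the other components of $\cS_k$.

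By the Chinese remainder theorem, the semi-local ring of $\cS$ at the generic points of $\cS_k$ contains an element $f$ which is non-constant on $\Gamma$ and zero on each $\Gamma_i$. Consider the function $f-t$ on the integral scheme $\cS\otimes_RR[t]_{(\pi)}$. It is a unit at the generic points of the special fibre, and its restriction to $(\Gamma_i)_{k(t)}$ is the constant $-t$. Let $z\in\Rat(\X_F)$ be its divisor on the generic fibre. Lemma \ref{sp}(3) gives $\spe(z)=\dv(f|_\Gamma-t)$, hence $\theta(z)=[\Gamma]$ by Lemma \ref{height}(2).
\end{proof}

\begin{cor}\label{criterion}
If $\Rat(X)_\bq=\Rat_\delta(X)_\bq$, then $CH_1(Y)_\bq$ is spanned by curves of degree at most $\delta$.
\end{cor}

\begin{proof}
Let $z\in\Rat(\X_K)$. A positive multiple of $z$ lies in $\Rat_\delta(X)$, hence in $\Rat_\delta(\X_L)$ for a finitely generated extension $L/K$. As $L$ is the function field of a smooth $K$-variety, Lemma \ref{retraction} shows that this multiple lies in $\Rat_\delta(\X_K)$. Now apply Theorem \ref{theta}.
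\end{proof}

\section{Zero-cycles on surfaces}\label{sect-surfaces}

\subsection{Jumps of the Picard number}

\begin{prop}\label{jumps}
Let $S$ be an integral scheme of finite type over $\bz$, given with an embedding of its function field in $\bc$. Let $\X\to S$ be a smooth projective family of geometrically connected surfaces, and set $X=\X_\bc$. If the set of points $s\in S$ with $\rho(\X_s)>\rho(X)$ is dense, then $X$ does not have bounded relations.
\end{prop}

\begin{proof}
The hypothesis is preserved if we replace $S$ by an integral \'etale $S$-scheme. So we may suppose that there are line bundles $L_1,\dots,L_\rho$ on $\X$ which give a basis of $NS(X)_\bq$.

Fix $\delta$. Integral curves of degree at most $\delta$ in the geometric fibres have bounded arithmetic genus, hence finitely many Hilbert polynomials. The relative effective Cartier divisors on $\X/S$ with these polynomials are parametrized by an $S$-scheme $\mathcal H$ of finite type. Let $U\subset S$ be a dense open subset avoiding the images of the non-dominant irreducible components of $\mathcal H$.

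Let $T$ be a dominant component, with universal divisor $\mathcal C$. There are integers $m>0$ and $a_i$ such that $M=\cO(m\mathcal C)\otimes\bigotimes_iL_i^{a_i}$ is numerically trivial on the geometric generic fibre of $\X_T\to T$. Then $M\cdot H=M^2=0$ on every fibre, so $M$ is numerically trivial on every geometric fibre by the Hodge index theorem. It follows that, in any geometric fibre over $U$, the numerical classes of the curves of degree at most $\delta$ lie in the span of $L_1,\dots,L_\rho$.

Choose $s\in U$ with $\rho(\X_s)>\rho(X)$, and let $R$ dominate $\cO_{S,s}$ as in Lemma \ref{dvr}. On the special fibre $Y$ of $\X_R$, the curves of degree at most $\delta$ do not span $CH_1(Y)_\bq$. By Corollary \ref{criterion} we have $\Rat(X)_\bq\neq\Rat_\delta(X)_\bq$.
\end{proof}

We shall use two known results on the existence of jumps.

\begin{thm}[\cite{SSTT}, and \cite{Tayou} in the case of bad reduction]\label{K3}
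Let $X$ be a K3 surface over a number field. There are infinitely many primes of good reduction at which the geometric Picard number of the reduction exceeds $\rho(X)$.
\end{thm}

\begin{thm}[\cite{CHM}]\label{NL}
Let $d\geq4$. In the space of smooth complex surfaces of degree $d$ in $\bp^3$, the locus $\rho>1$ is a countable union of closed subvarieties. Its irreducible components of codimension $p_g=\binom{d-1}{3}$ have Zariski dense union.
\end{thm}

\subsection{The main results}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{families} and the remark preceding it, we have to show that $X$ does not have bounded relations. By Lemma \ref{quotient} we may suppose that $X$ is itself one of the listed varieties.

In cases (1) and (2), spread $X$ out to a family $\X\to S$ of K3 surfaces or abelian surfaces as in Proposition \ref{jumps}. Let $U\subset S$ be a dense open subset, and let $s$ be a closed point of $U_\bq$. Its residue field $F$ is a number field, $\rho(\X_s)\geq\rho(X)$, and $s$ extends to a morphism $\Spec\cO_F[1/n]\to U$ for some $n$. In case (1), Theorem \ref{K3} gives a point of $U$ where the Picard number exceeds $\rho(\X_s)$. In case (2) we apply the same theorem to the Kummer surface of $\X_s$. Away from characteristic $2$, the Kummer construction commutes with good reduction and adds $16$ to the Picard number, so the conclusion is the same. Hence Proposition \ref{jumps} applies.

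In case (3), Proposition \ref{jumps} applies to the universal smooth surface of degree $d$ over $\bz$, by Theorem \ref{NL}.

In case (4), write $X=Y_\bc$, where $Y$ is defined over a countable algebraically closed field $k\subset\bc$. Choose $v\in\bc\setminus k$, and consider the constant family over $R=k[v]_{(v)}$. If $X$ had bounded relations, then $CH_1(Y)_\bq$ would be spanned by curves of bounded degree, by Corollary \ref{criterion}. These fall into finitely many algebraic equivalence classes. Since every cycle on $X$ is algebraically equivalent to one defined over $k$, this contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
A surface of Kodaira dimension at most $0$ with $p_g>0$ maps onto its minimal model, which is a K3 surface or an abelian surface. So Theorem \ref{main} applies. If instead $p_g=0$, then the Albanese map is injective by \cite{BKL}, and Proposition \ref{positive} applies.

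Let $X=E\times E'$, and suppose that the elements $\sum_ia_i(u)\otimes b_i(u)$ span the kernel of (\ref{symbol}) over $\bq$. By Proposition \ref{families}, the cycles $\sum_i\langle a_i(u),b_i(u)\rangle$ lie in a single $\Rat_\delta(X)_\bq$. We take $\delta$ at least as large as the degrees of the curves $E\times\{b\}$ and $\{a\}\times E'$. Then $\langle a,b\rangle$ is bilinear modulo $\Rat_\delta(X)$. Any $z\in\Rat(X)$ can be written as
$$z=z_1+z_2+\sum_jn_j\langle c_j,c'_j\rangle,$$
where $z_1$ and $z_2$ are cycles of degree zero on $E\times\{0\}$ and $\{0\}\times E'$. Projecting to the two factors shows that $z_1$ and $z_2$ are principal divisors on these curves. So $\sum n_jc_j\otimes c'_j$ lies in the kernel of (\ref{symbol}), and we obtain $z\in\Rat_\delta(X)_\bq$. This contradicts Theorem \ref{main}(2).

Finally, an integral curve of degree $de$ on a very general surface of degree $d\geq5$ has geometric genus at least $1+e(d(d-5)+1)/2$ by \cite{CR}. Curves of bounded genus thus have bounded degree, and we apply Theorem \ref{main}(3).
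\end{proof}

\subsection{The length of relations}

\begin{proof}[Proof of Theorem \ref{length}]
Let $\X\to S$ be the universal smooth surface of degree $d$ over $\bq$, so that $X$ is given by an embedding $\bq(S)\subset\bc$. By Theorem \ref{NL}, the locus $\rho>1$ has an irreducible component of codimension $p_g$. This component is the image of a component of a Hilbert scheme, so it is defined over $\overline\bq$. Let $O$ be the strict henselization of $S$ at the image of its generic point, and extend the given embedding to $O\subset\bc$. Then $O$ is regular of dimension $p_g$, the closed fibre $Y_0$ of $\X_O$ has $\rho>1$, and all other fibres have $\rho=1$.

Choose a line bundle $L$ on $Y_0$ which is not numerically trivial and satisfies $L\cdot H=0$. Let $R$ dominate $O$ as in Lemma \ref{dvr}, and let $K$, $V$ and $\theta$ be attached to $\X_R$ as in Section \ref{sect-theta}. By Theorem \ref{theta}(2), the function $z\mapsto L\cdot\theta(z)$ is non-zero on $\Rat(\X_K)$. If the relations of length $N$ generated $\Rat(X)_\bq$, then by Lemma \ref{retraction} the same would hold over $K$. It is therefore enough to prove that
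$$L\cdot\theta(z)=0\quad\text{for}\quad z=\sum_{i=1}^N([x_i]-[y_i])\in\Rat(\X_K).$$

The points $x_i,y_i$ define a $K$-point of the $2N$-fold fibre power of $\X_O$. Let $W$ be the normalization of the closure of its image. It is projective and dominant over $\Spec O$. For a point $w$ of the closed fibre of $W$, the dimension formula gives
$$\dim\cO_{W,w}\geq\dim O-4N\geq2.$$
Let $\mu:W'\to W$ be a projective resolution of singularities. We have just seen that every prime divisor of $W'$ contained in the closed fibre is $\mu$-exceptional.

Let $p:\X_{W'}\to W'$ be the projection. The points $x_i,y_i$ extend to sections of $p$, so $z$ extends to a cycle $Z$ of codimension two. Its class is torsion on the generic fibre. Hence, for some $m>0$, the cycle $mZ$ is rationally equivalent to a sum $\sum_jn_jZ_j$ of integral subschemes which do not dominate $W'$.

We now use $\ell$-adic cohomology. The schemes $W'$ and $\X_{W'}$ are limits of smooth $\bq$-varieties, so cycle classes and purity are available. By proper base change, $c_1(L)$ extends to a class $\lambda\in H^2(\X_O,\bq_\ell(1))$, and $\lambda\cdot H=0$ on every fibre. Set
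$$c:=p_*(\mathrm{cl}(Z)\cup\lambda)=\sum_i(x_i^*\lambda-y_i^*\lambda)\in H^2(W',\bq_\ell(1)).$$
The second expression shows that $c$ is pulled back from $W$.

The class $p_*(\mathrm{cl}(Z_j)\cup\lambda)$ has support in $D_j:=p(Z_j)$. By purity it vanishes unless $D_j$ is a divisor. In that case it equals $a_j\,\mathrm{cl}(D_j)$, where $a_j$ is the degree of $\lambda$ on the generic fibre of $Z_j\to D_j$. If $D_j$ is not contained in the closed fibre of $W'$, this generic fibre is a curve on a surface with $\rho=1$, so $a_j=0$. Otherwise $a_j$ is an integer and $D_j$ is $\mu$-exceptional. Thus $mc$ is the class of a $\mu$-exceptional divisor $D$.

Since $c$ comes from $W$, the divisor $D$ has degree zero on every curve contracted by $\mu$. By the negativity lemma, an exceptional divisor with this property is zero (\cite[Lemma 3.39]{KM}; the proof by reduction to surfaces applies to our excellent schemes). Hence $c=0$.

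By properness, our $K$-point of $W'$ extends to $V$. Its reduction gives a morphism from a smooth projective curve $B$ to the closed fibre of $W'$, along which $x_i$ and $y_i$ become $\bar x_i$ and $\bar y_i$. Pulling back $c$ to $B$, we find $\sum_i(\deg\bar x_i^*L-\deg\bar y_i^*L)=0$, that is, $L\cdot\theta(z)=0$.
\end{proof}

\section{Somekawa $K$-groups}

\subsection{Decomposable relations}
Let $J$ be an abelian variety over an algebraically closed field $K$. By definition \cite{Somekawa}, the group $K(K;J,\dots,J)$ is the quotient of $J(K)^{\otimes n}$ by the subgroup $W_n(K)$ generated by the Weil relations
\begin{equation}\label{weil}
\sum_{x\in D(K)}\ord_x(f)\,g_1(x)\otimes\dots\otimes g_n(x).
\end{equation}
Here $D$ is a smooth projective curve, $f\in K(D)^\times$, and the $g_i:D\to J$ are morphisms. We call (\ref{weil}) \emph{decomposable} if some $g_i$ is constant. The decomposable relations generate the subgroup $W_n^{\mathrm{dec}}(K)$ of consequences of relations in fewer than $n$ variables.

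Let $C$ be a smooth projective curve with base point $o$, and let $\Delta\subset C^n$ be the small diagonal. Let $e_i:C^n\to C^n$ replace the $i$-th coordinate by $o$, and consider the projector $\Pi=\prod_i(1-e_{i*})$ on cycles. Then $\Pi[\Delta]$ is the usual modified diagonal. We write $A_1(-)$ for the group of one-cycles with rational coefficients modulo algebraic equivalence.

\begin{prop}\label{diagonal}
Let $C$ be a smooth projective complex curve with Jacobian $J$, and let $n\geq3$. If $W_n(\bc)_\bq=W_n^{\mathrm{dec}}(\bc)_\bq$, then $\Pi[\Delta]=0$ in $A_1(C^n)$.
\end{prop}

\begin{proof}
We view $(C,o)$ as defined over a countable algebraically closed field $k\subset\bc$. Choose $t\in\bc\setminus k$, and let $\Lambda$ be the algebraic closure of $k(t)$ in $\bc$. Section \ref{sect-h} gives a map $\Pi h:Z_0(C^n_\Lambda)\to A_1(C^n)$.

Suppose that $\Gamma\subset C^n_\Lambda$ is an integral curve on which the $i$-th coordinate is constant. We claim that
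\begin{equation}\label{vanish}
\Pi h(\dv g)=0\quad\text{for all }g\in\Lambda(\Gamma)^\times.
\end{equation}
Indeed, by Lemma \ref{height}(1), $h(\dv g)$ is a combination of curves of $C^n$ on which the $i$-th coordinate is constant. Such a curve is algebraically equivalent to its image under $e_i$, so it is killed by $\Pi$.

For divisors $D_1,\dots,D_n$ of degree zero on $C_\Lambda$, consider $\Pi h(D_1\times\dots\times D_n)$. This is multilinear, and by (\ref{vanish}) it vanishes when some $D_i$ is principal. Since $h$ commutes with $\Pi$, we obtain a homomorphism
$$\tau:J(\Lambda)^{\otimes n}\longrightarrow A_1(C^n),\qquad\bigotimes_i([x_i]-[o])\mapsto\Pi h(x_1,\dots,x_n).$$

Let us check that $\tau$ kills a relation (\ref{weil}) in which, say, $g_1$ is constant. Replacing $D$ by a finite cover multiplies the relation by the degree. So we may write $g_i=\sum_j([\gamma_{ij}]-[o])$ with morphisms $\gamma_{ij}:D\to C_\Lambda$, the $\gamma_{1j}$ being constant. The value of $\tau$ is then a sum of terms $\Pi h(\gamma_*\dv f)$, where $\gamma:D\to C^n_\Lambda$ has constant first coordinate. Each term vanishes by (\ref{vanish}).

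Now choose a non-constant $f\in k(C)$ and set
$$w=\sum_{x\in C(\Lambda)}\ord_x(f-t)\,([x]-[o])^{\otimes n}\in W_n(\Lambda).$$
Lemma \ref{height}(2), applied to $\Delta$, gives $\tau(w)=\Pi[\Delta]$. By hypothesis, a positive multiple of $w$ is a sum of decomposable relations over $\bc$. This identity involves finitely many curves, morphisms, functions and points, and finitely many additive relations in $J(\bc)$. We spread these out over a $\Lambda$-variety and specialize at a general $\Lambda$-point. This shows that the same multiple of $w$ lies in $W_n^{\mathrm{dec}}(\Lambda)$. Hence $\tau(w)=0$.
\end{proof}

\subsection{Examples}

\begin{proof}[Proof of Theorem \ref{somekawa}]
Embed $C$ in $J$ by means of $o$. In $A_1(J)$ we have Beauville's decomposition \cite{Beauville}
$$[C]=\sum_{s\geq0}C_{(s)},\qquad[j]_*C_{(s)}=j^{s+2}C_{(s)},$$
where $[j]$ denotes multiplication by $j$. The sum map $C^n\to J$ sends $\Pi[\Delta]$ to
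$$\sum_{j=0}^n(-1)^{n-j}\binom nj[j]_*[C]=\sum_s\Big(\sum_{j=0}^n(-1)^{n-j}\binom njj^{s+2}\Big)C_{(s)}.$$
The coefficient of $C_{(s)}$ counts the surjections from a set with $s+2$ elements onto a set with $n$ elements. As the decomposition is direct, we have $\Pi[\Delta]\neq0$ whenever $C_{(s)}\neq0$ for some $s\geq n-2$.

For a very general curve of genus at least $3$, Ceresa's theorem \cite{Ceresa} gives $[C]\neq[-1]_*[C]$ in $A_1(J)$, so $C_{(s)}\neq0$ for some odd $s$. For any given $s$, Voisin \cite{Voisin} proved that $C_{(s)}\neq0$ in $A_1(J)$ for a very general curve of sufficiently large genus. We conclude by Proposition \ref{diagonal}.
\end{proof}

\end{document}
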